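# Sum-of-Squares Certificates for Random Tensors via Turbo Message Passing: Exact Value and Sharp Recovery Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract**—The degree-$2k$ sum-of-squares (SoS) relaxation is the basic semidefinite program for maximizing a form of degree $2k$ on the unit sphere. On a Gaussian tensor, its value has been known only up to a multiplicative factor. We determine the leading constant for every fixed $k\ge2$. A random quartic in $n$ variables, for example, has SoS value $(0.2529\ldots+o(1))\,n$, about $44\%$ of the spectral bound. We also find the exact threshold of this relaxation for tensor principal component analysis (PCA). It lies strictly below the benchmark for tensor unfolding. The proof alternates a divergence-free spectral denoiser with tensor symmetrization. We establish a state evolution for this iteration and turn its iterates into primal and dual certificates with matching values.

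## I. Introduction

Maximizing a homogeneous polynomial on the unit sphere is NP-hard from degree three on. A standard tractable substitute is the SoS relaxation [1], [2]. For a form $p$ of degree $2k$ in $n$ variables, it is

$$
\operatorname{SoS}(p)=\min\{\theta:\ \theta\|x\|^{2k}-p(x)\ \text{is a sum of squares}\}. \tag{1}
$$

Its behavior on random forms matters in several settings.

- **Tensor PCA:** it gives an estimator of a rank-one tensor hidden in noise [3], [4].
- **Certification:** it bounds the injective norm of a random tensor [5].
- **Real algebraic geometry:** it measures the gap between nonnegative forms and sums of squares [7].

Let $G$ be a tensor of order $2k$ with independent $\mathcal N(0,1)$ entries, and let $v$ be a fixed unit vector. We study

$$
p_\lambda(x)=s_n^{-1}\langle G,x^{\otimes2k}\rangle+\lambda\langle v,x\rangle^{2k},\qquad s_n=\sqrt{\frac{k!\,n^k}{(2k)!}},\qquad \lambda\ge0. \tag{2}
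$$

In this normalization, the symmetrized noise unfolds to a matrix whose limiting spectrum is the semicircle law on $[-2,2]$. The spectral benchmarks are therefore $2$ for certification and $\lambda=1$ for recovery. The relaxation (1) optimizes over all matrices that represent the same form. The question is how much this freedom gains.

Our contributions are the following.

- **Contribution 1.** *(Exact value and threshold):* For every fixed $k\ge2$, we prove that $\operatorname{SoS}(p_\lambda)\to\max\{\kappa_k,\lambda\}$ for an explicit $\kappa_k\in(1/2,1)$. The optimizer recovers $v$ when $\lambda>\kappa_k$, and its overlap with $v^{\otimes 2k}$ vanishes when $\lambda<\kappa_k$.
- **Contribution 2.** *(State evolution):* We analyze a turbo iteration whose linear module is a deterministic sum of permutations of tensor indices. The state evolution (SE) is proved without any independence assumption on the iterates.
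- **Contribution 3.** *(Exact certificates):* We show how to repair a matrix that is positive semidefinite up to a small mean-square error, while preserving the linear constraints exactly.

### A. Prior Work Related to Contribution 1

Montanari and Richard [3] introduced tensor PCA and its unfolding algorithm. Hopkins, Shi and Steurer [4] located the degree-four SoS threshold up to logarithmic factors. The closest result is due to Bhattiprolu, Guruswami and Lee [5]. They bound the degree-$2k$ value from both sides, matching in the power of $n$ but not in the constant. Lower bounds at higher degree appear in [6].

Sharp thresholds are known for spectral methods, including unfolding [8] and Kikuchi matrices [9], [10]. These methods use one prescribed matrix. To our knowledge, the leading constant of (1) was not known for any $k\geq2$. The analogous question for ellipsoid fitting is studied in [11], [12].

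### B. Prior Work Related to Contribution 2

Alternating a trace-free linear map with a divergence-free denoiser is the principle of turbo compressed sensing, orthogonal AMP and vector AMP [13]–[15]. Extrinsic spectral denoisers and their divided-difference derivatives are analyzed in [16]. Those works use a random sensing operator, whereas our linear map is fixed. Our convergence argument uses a covariance recursion in the manner of Bolthausen [17].

A partial transpose can turn a Wishart spectrum into a semicircle [18], [19]. We need a version of this fact for arbitrarily nested nonlinear operations. Our moment bound refines the separator argument for graph matrices [20].

### C. Prior Work Related to Contribution 3

Convergence of a spectral distribution does not exclude a few negative eigenvalues, and one negative eigenvalue invalidates a certificate. SoS lower bounds usually exclude such eigenvalues by high trace moments [6], [20]. We remove them with a correction, whose side effects are controlled by the Maurey–Pisier inequality [21].

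### D. Organization and Notation

Section II constructs the iteration, and Section III derives its SE. Section IV proves the main theorem. Section V evaluates the constants. The remaining proofs are in the appendices. Throughout, $k\ge2$ is fixed and $n\to\infty$.

**NOMENCLATURE**

| Symbol | Meaning |
|---|---|
| $\mathrm{Sym}^k$, $N$ | Symmetric tensors in $(\mathbb R^n)^{\otimes k}$, and their dimension $N\sim n^k/k!$ |
| $\mathcal S$, $I$ | Symmetric operators on $\mathrm{Sym}^k$, and the identity on $\mathrm{Sym}^k$ |
| $\mathcal L$, $\Pi$ | Fully symmetric tensors of order $2k$, and the projection onto them |
| $\tau(X)$ | $\operatorname{tr}(X)/N$ |
| $\Vert X\Vert$, $\Vert X\Vert_F$, $\Vert X\Vert_2$ | Operator norm, Frobenius norm, and $(\mathbb E\tau(X^2))^{1/2}$ |
| $x_+$, $x_-$ | $\max(x,0)$ and $\max(-x,0)$ |
| $g$ | Scalar variable with density $\sqrt{4-x^2}/(2\pi)$ |
| $U_r$ | Its orthonormal polynomials: $U_0=1$, $U_1=x$, $U_{r+1}=xU_r-U_{r-1}$ |
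| $m$, $\alpha$, $a$ | $m=\frac12\binom{2k}{k}$, $\alpha=1/m$, $a=1-\alpha$ |

## II. Turbo Message Passing for the SoS Relaxation

### A. System Model

Let $\Gamma\subset S_{2k}$ be the group that permutes the $k$ row indices, permutes the $k$ column indices, and exchanges the two sets. It has index $m$ in $S_{2k}$. We identify $\mathcal S$ with the $\Gamma$-invariant tensors of order $2k$, so that $\mathcal L\subset\mathcal S$. Write $\mathcal L^\perp$ for the orthogonal complement in $\mathcal S$.

For $X\in\mathcal S$, put $q_X(x)=\langle x^{\otimes k},Xx^{\otimes k}\rangle$. Then $q_X=q_{X'}$ exactly when $X-X'\in\mathcal L^\perp$. The sums of squares are the forms $q_X$ with $X\succeq0$. Semidefinite duality gives

$$
\operatorname{SoS}(q_X)=\max\{\langle X,M\rangle:\ M\in\mathcal L,\ M\succeq0,\ \operatorname{tr}M=1\}. \tag{3}
$$

With $W=s_n^{-1}\Pi G$ and $u=v^{\otimes k}$, we have $p_\lambda=q_{W+\lambda uu^T}$.

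### B. Details for the Spectral Denoiser

Define $b(y)=\mathbb E[g(g-y)_+]$ and $e(y)=\mathbb E(g-y)_+$. The function $b$ decreases strictly from $1$ to $0$ on $[-2,2]$, and $b(y)+b(-y)=1$. Let $\xi\in(0,2)$ solve $b(\xi)=\alpha$, and set

$$
e_-=e(\xi),\qquad e_+=e(-\xi)=e_-+\xi,\qquad \beta=\sqrt{\frac{e_+e_-}{a\alpha}}.
$$

The constant in our main theorem is

$$
\kappa_k=\sqrt{(m-1)\frac{e_-}{e_+}}=\frac{a\beta}{e_+}=\frac{e_-}{\alpha\beta}. \tag{4}
$$

The denoiser is a threshold function with its constant and linear parts removed:

$$
D(x)=(x+\xi)_+-e_+-ax=(x+\xi)_--e_-+\alpha x. \tag{5}
$$

It acts on the eigenvalues of an element of $\mathcal S$.

**Lemma 1** (Denoiser parameters). *We have $D=\sum_{r\ge2}d_rU_r$ in $L^2(g)$, with*

$$
\sum_r d_r^2=a\alpha(1-\beta^2),\qquad \sum_r r\,d_r^2\le a\alpha.
$$

*Moreover, $\kappa_k<1$, and $\kappa_k$ decreases strictly to $1/2$ as $k\to\infty$.*

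*Proof:* See Appendix A. ∎

### C. Details for the Linear Module

Let $X^\sigma$ denote $X$ with its indices permuted by $\sigma\in S_{2k}$. On $\mathcal S$, define

$$
RX=m\Pi X-X=\frac1{|\Gamma|}\sum_{\sigma\notin\Gamma}X^\sigma .
$$

The map $R$ is self-adjoint, with eigenvalue $m-1$ on $\mathcal L$ and $-1$ on $\mathcal L^\perp$. Hence

$$
R^2=(m-1)+(m-2)R,\qquad X+RX\in\mathcal L,\qquad X-\frac{RX}{m-1}\in\mathcal L^\perp. \tag{6}
$$

Let $C$ contract the first two indices of a tensor in $\mathrm{Sym}^k$, and put $J=C^*C\in\mathcal S$. Let $Q$ be the projection onto $\ker J$. This kernel is the space of traceless symmetric tensors, which is irreducible under $O(n)$. Finally, let $M_0=\mathbb E[\zeta^{\otimes2k}]/k!\in\mathcal L$, where $\zeta$ is standard Gaussian in $\mathbb R^n$.

**Lemma 2** (Trace directions). *We have*

$$
q_J=q_I=\|x\|^{2k},\qquad \tau(Q)\to1,\qquad I-Q\preceq\tbinom k2J/n.
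$$

*Also, $M_0\succeq I+J/2$, $\tau(M_0)\to1$, and $\tau(WM_0)\to0$ in probability.*

*Proof:* See Appendix A. ∎

### D. Overall Algorithm

**Algorithm 1** (Turbo iteration). Set $Y_0=W$. For $t=0,1,\dots$, compute:

1. $D_t=D(Y_t)-\mathbb ED(Y_t)$ *(spectral denoiser)*
2. $Y_{t+1}=\beta W+a^{-1}RD_t$ *(linear module)*
3. $F_t=D_t+aY_{t+1}$ and $H_t=D_t-\alpha Y_{t+1}$ *(primal and dual candidates)*

Since $a/(m-1)=\alpha$, the identities (6) give

$$
F_t\in\mathcal L,\qquad H_t\in-\alpha\beta W+\mathcal L^\perp. \tag{7}
$$

Write $\Delta_t=Y_{t+1}-Y_t$. By (5),

$$
\begin{aligned}
F_t&=(Y_t+\xi I)_+-e_+I+a\Delta_t-\mathbb ED(Y_t),\\
H_t&=(Y_t+\xi I)_--e_-I-\alpha\Delta_t-\mathbb ED(Y_t).
\end{aligned} \tag{8}
$$

Thus both candidates satisfy their linear constraints exactly. They are nearly bounded below once $\Delta_t$ and $\mathbb ED(Y_t)$ are small.

## III. Asymptotic Performance Analysis

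### A. Preliminaries

A *network* is a multigraph whose vertices each have $2k$ slots. The slots are joined in pairs by edges, except for $k$ ordered left legs and $k$ ordered right legs. Placing $W$ at each vertex and summing over edge indices produces an $n^k\times n^k$ matrix. A *chain* joins the right legs of each network in a list to the left legs of the next.

**Definition 1** (Letters). A single vertex is a letter. Take a chain of at least two letters, and redistribute its legs into $k$ left and $k$ right legs, in any order. If the new left legs include both an old left leg and an old right leg, the result is a letter.

We evaluate letters with Wick ordering, which projects every entry onto its top Wiener chaos. Let $\mathcal Y$ consist of the formally $\Gamma$-invariant finite linear combinations of letters, with coefficients independent of $n$. Write $\diamond$ for matrix multiplication with Wick products of the entries. By construction,

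$$
Y\in\mathcal Y,\quad r\ge2\quad\Longrightarrow\quad R(Y^{\diamond r})\in\mathcal Y. \tag{9}
$$

**Definition 2** (Admissible sequences). A sequence of random $X\in\mathcal S$ is admissible if, for every $\epsilon>0$, some $Y\in\mathcal Y$ satisfies $\limsup_n\|X-Y\|_2\le\epsilon$.

We write $c(X,X')=\lim_n\mathbb E\tau(XX')$ whenever the limit exists.

**Lemma 3** (Moments of letters). *The limit $c$ exists on $\mathcal Y\times\mathcal Y$. Divide $Y^{(1)},\dots,Y^{(p)}\in\mathcal Y$ into consecutive blocks. Multiply by $\diamond$ within each block, and in the ordinary way between blocks. The expected normalized trace of the product converges to*

$$
\sum_\pi\prod_{\{i,j\}\in\pi}c(Y^{(i)},Y^{(j)}),
$$

*where $\pi$ ranges over the noncrossing pairings of $\{1,\dots,p\}$ with no pair inside a block.*

*Proof:* See Appendix B. ∎

With blocks of size one, Lemma 3 says that $\mathcal Y$ is asymptotically a semicircular family. By the Hoffman–Wielandt inequality, $c$ extends to admissible sequences. If $X$ is admissible and $c(X,X)=\delta^2$, then

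$$
\mathbb E\tau f(X)\to\mathbb Ef(\delta g) \tag{10}
$$

for every continuous $f$ of at most quadratic growth.

### B. Transfer Function of One Iteration

**Lemma 4** (Covariance transfer). *Let $X,X'$ be admissible, with $c(X,X)=c(X',X')=1$. Then $\|\mathbb ED(X)\|_2\to0$, and $c(D(X),Z)=0$ for every admissible $Z$. The sequence $RD(X)$ is admissible, and*

$$
c(RD(X),W)=0,\qquad c(RD(X),RD(X'))=(m-1)\sum_{r\ge2}d_r^2\,c(X,X')^r .
$$

*Proof:* See Appendix B. ∎

### C. SE for the Overall Algorithm

**Theorem 1** (State evolution). *Every $Y_t$ is admissible, with $c(Y_t,Y_t)=1$ and $c(W,Y_{t+1})=\beta$. The correlations $c_t=c(Y_t,Y_{t+1})$ satisfy*

$$
c_0=\beta,\qquad c_{t+1}=\psi(c_t),\qquad \psi(c)=\beta^2+\frac1{a\alpha}\sum_{r\ge2}d_r^2c^r. \tag{11}
$$

*Proof:* The matrix $W$ is a letter. Its variance is $\lim\dim\mathcal L/(Ns_n^2)=1$. Apply Lemma 4 inductively, using $(m-1)/a^2=1/(a\alpha)$. The centering in Algorithm 1 vanishes in $\|\cdot\|_2$, so it does not affect these limits. The variance stays equal to one because $\psi(1)=1$ by Lemma 1. ∎

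## IV. Convergence Analysis and the Exact SoS Value

### A. Convergence of the State Evolution

**Lemma 5.** *We have $\delta_t:=\sqrt{2(1-c_t)}\to0$ as $t\to\infty$. For each fixed $t$,*

$$
\big\|(F_t+(e_++2\delta_t)I)_-\big\|_2\to0,\qquad \big\|(H_t+(e_-+2\delta_t)I)_-\big\|_2\to0.
$$

*Proof:* On $[0,1]$, the function $\psi$ is increasing and strictly convex. Lemma 1 gives $\psi(1)=1$ and $\psi'(1)\le1$. Therefore $\psi(c)>c$ for $c<1$, and $c_t\uparrow1$.

The difference $\Delta_t$ is admissible with variance $\delta_t^2$. By (10), clipping its eigenvalues to $[-2\delta_t,2\delta_t]$ changes it by $o(1)$ in $\|\cdot\|_2$. The claims now follow from (8) and Lemma 4, because $\|X_-\|_F$ is the distance from $X$ to the positive semidefinite cone. ∎

### B. From Approximate to Exact Feasibility

**Definition 3** (Regular sequences). A sequence $X=f_n(W)\in\mathcal S$ is regular if $\mathbb EX=0$, the map $f_n$ is $O(n)$-equivariant, and its Frobenius Lipschitz constant is bounded independently of $n$.

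A Lipschitz scalar function acts on symmetric matrices with the same Frobenius Lipschitz constant. Hence $Y_t$, $F_t$ and $H_t$ are regular for each fixed $t$.

We use the following consequence of Gaussian concentration. Let $\Phi_X$ be a multilinear form in a fixed number of vectors, of total dimension $d$. Suppose that it depends linearly on $X$ and is $O(\|X\|_F)$ on unit vectors. For regular $X$, each such value is centered and sub-Gaussian with variance proxy $O(n^{-k})$. A net of size $e^{O(d)}$ therefore gives

$$
\mathbb E\sup_{\text{unit vectors}}|\Phi_X|=O\big(\sqrt{d/n^k}\big). \tag{12}
$$

**Lemma 6** (Repair). *Let $X$ be regular, let $\theta>0$, and suppose that $\|(X+\theta I)_-\|_2\to0$. For every $\epsilon>0$ there is a regular $K$ with $\|K\|_2\to0$ such that, for each fixed $\gamma\in[-1,1]$,*

$$
X+K+\gamma RK\succeq-(\theta+\epsilon)I-\epsilon J
$$

*with probability tending to one.*

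*Proof:* See Appendix C. ∎

### C. Exact Value and Recovery Threshold

**Theorem 2** (Main result). *Fix $k\ge2$ and $\lambda\ge0$. Then*

$$
\operatorname{SoS}(p_\lambda)\to\max\{\kappa_k,\lambda\}\quad\text{in probability.}
$$

*Let $\widehat M$ be any maximizer of (3) for $p_\lambda$. In probability, $\langle u,\widehat Mu\rangle\to1$ if $\lambda>\kappa_k$, and $\langle u,\widehat Mu\rangle\to0$ if $\lambda<\kappa_k$.*

Since $\widehat M\succeq0$ has trace one, its top eigenvector recovers $v^{\otimes k}$ up to sign when $\lambda>\kappa_k$.

### D. Proof of Theorem 2

All inequalities below hold with probability tending to one. Write $p\preceq p'$ when $p'-p$ is a sum of squares.

*Step 1: Lower bound.* Fix $t$ and $\epsilon>0$. Apply Lemma 6 to $F_t$, with $\theta=e_++2\delta_t$ and $\gamma=1$. By (6), (7) and Lemma 2,

$$
M=(\theta+2\epsilon)M_0+F_t+K+RK
$$

belongs to $\mathcal L$ and is positive semidefinite.

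The matrix $F_t$ is regular, so $\tau(F_t)\to0$ in probability. Theorem 1 and Lemma 4 give $\mathbb E\tau(WF_t)\to a\beta$. The Gaussian Poincaré inequality gives $\operatorname{Var}\tau(WF_t)=O(N^{-2})$. The correction $K+RK$ vanishes in $\|\cdot\|_2$. Consequently,

$$
\tau(M)\to\theta+2\epsilon,\qquad \tau(WM)\to a\beta
$$

in probability.

Insert $M/\operatorname{tr}M$ into (3), and then let $\epsilon\to0$ and $t\to\infty$. By (4), $\operatorname{SoS}(p_0)\ge\kappa_k-o(1)$. The spike is a square, so $\operatorname{SoS}(p_\lambda)\ge\operatorname{SoS}(p_0)$. Also, $\operatorname{SoS}(p_\lambda)\ge p_\lambda(v)=\lambda+o(1)$.

*Step 2: Upper bound without a spike.* Apply Lemma 6 to $H_t$, with $\gamma=-1/(m-1)$, and divide the repaired matrix by $-\alpha\beta$. Take $t$ large and the repair tolerance small. By (4), (6) and (7), for every $\epsilon>0$ we obtain a regular $Z$ with

$$
q_Z=p_0,\qquad Z\preceq(\kappa_k+\epsilon)I+\epsilon J. \tag{13}
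$$

Since $q_J=q_I$, this proves $\operatorname{SoS}(p_0)\le\kappa_k+2\epsilon$.

*Step 3: Upper bound with a spike.* Write $x=sv+z$ with $z\perp v$. Let $S\in\mathcal S$ project onto the tensors with at most one factor $v$, the other factors lying in $v^\perp$.

Expand $q_Z-q_{SZS}$ according to the positions of the factors $v$. Every term contains at least two of them. Extracting two gives

$$
q_Z(x)-q_{SZS}(x)=s^2\langle x^{\otimes(k-1)},Ax^{\otimes(k-1)}\rangle .
$$

Here the $n^{k-1}\times n^{k-1}$ matrix $A$ is linear in $Z$ and satisfies $\|A\|_F=O(\|Z\|_F)$. By (12), $\mathbb E\|A\|=O(n^{-1/2})$. Since $s^2\|x\|^{2k-2}\preceq\|x\|^{2k}$, it follows that

$$
q_Z-q_{SZS}\preceq o(1)\|x\|^{2k}.
$$

Direct contraction gives

$$
q_{SJS}=\|z\|^{2k}+(k-2)s^2\|z\|^{2k-2}\preceq\|x\|^{2k}.
$$

Finally, $Su=0$ because $k\ge2$. Hence

$$
(\kappa_k+\epsilon)S+\lambda uu^T\preceq\max\{\kappa_k+\epsilon,\lambda\}I.
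$$

Compress (13) by $S$ and combine these three bounds. We obtain

$$
p_\lambda\preceq\big(\max\{\kappa_k+\epsilon,\lambda\}+\epsilon+o(1)\big)\|x\|^{2k}.
$$

This proves the convergence of the value.

*Step 4: Recovery.* For every $\lambda'\geq0$, (3) implies

$$
\operatorname{SoS}(p_{\lambda'})\ge\operatorname{SoS}(p_\lambda)+(\lambda'-\lambda)\langle u,\widehat Mu\rangle .
$$

Choose $\lambda'$ strictly between $\lambda$ and $\kappa_k$. Both values converge, and $0\le\langle u,\widehat Mu\rangle\le1$. The two overlap limits follow. ∎

## V. Numerical Values

With $\xi=2\cos\phi$, the defining equations become

$$
\phi-\tfrac23\sin2\phi+\tfrac1{12}\sin4\phi=\frac\pi m,\qquad
\pi e_-=\tfrac43\sin^3\phi+2\sin\phi\cos^2\phi-2\phi\cos\phi .
$$

The table lists their solutions. No simulation is involved.

| Order $2k$ | $m$ | $\xi$ | $\kappa_k$ | Ratio to the spectral bound, $\kappa_k/2$ |
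|---|---|---|---|---|
| 4 | 3 | 0.401 | 0.876 | 0.438 |
| 6 | 10 | 1.102 | 0.691 | 0.345 |
| 8 | 35 | 1.480 | 0.604 | 0.302 |
| $\to\infty$ | $\to\infty$ | 2 | 1/2 | 1/4 |

For order four, $s_n=n/\sqrt{12}$. The SoS value of $\langle G,x^{\otimes4}\rangle$ is therefore $(0.2529\ldots+o(1))n$.

## VI. Conclusions

We determined the asymptotic value of the basic SoS relaxation for Gaussian tensors of every fixed even order, together with its threshold for tensor PCA. Both are governed by one scalar equation for the semicircle law. A single iteration supplies the primal and the dual certificate.

The results do not cover odd orders, higher levels of the hierarchy, or recovery at $\lambda=\kappa_k$. They also give no rate of convergence.

## Appendix A: Proofs Related to the Algorithm Design

### A. Proof of Lemma 1

Let $\eta(x)=(x+\xi)_+$. Then $\mathbb E\eta(g)=e_+$ and $\mathbb E[g\eta(g)]=b(-\xi)=a$, so $d_0=d_1=0$. Also $\mathbb E\eta(g)^2=a+\xi e_+$. Hence

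$$
\sum_rd_r^2=a+\xi e_+-e_+^2-a^2=a\alpha-e_+e_-.
$$

Write $f^{[1]}(x,y)=(f(x)-f(y))/(x-y)$, and let $g'$ be an independent copy of $g$. The recurrence for $U_r$ gives

$$
U_r^{[1]}(x,y)=\sum_{i+j=r-1}U_i(x)U_j(y).
$$

Therefore

$$
\mathbb E[f^{[1]}(g,g')U_i(g)U_j(g')]=\mathbb E[f(g)U_{i+j+1}(g)]
$$

for polynomials $f$. The identity extends to Lipschitz $f$ by approximation with uniformly bounded derivatives.

In particular, $\mathbb E\eta^{[1]}=a$. Since $0\le\eta^{[1]}\le1$, Bessel's inequality gives

$$
\sum_rr\,d_r^2\le\mathbb E(\eta^{[1]}-a)^2\le a-a^2=a\alpha.
$$

For the last assertion, put $\mu(y)=b(y)/e(y)$. This is the mean of $g$ under the weight $(g-y)_+$. These weights have monotone likelihood ratios, so $\mu$ increases strictly from $\mu(-2)=1/2$ to $\mu(2^-)=2$. Now $\kappa_k^2=\mu(-\xi)/\mu(\xi)$, and $\xi>0$ increases to $2$ with $k$. ∎

### B. Proof of Lemma 2

The identity $q_J=\|x\|^{2k}$ follows from $Cx^{\otimes k}=\|x\|^2x^{\otimes(k-2)}$. The rank of $J$ is $O(n^{k-2})$, so $\tau(Q)\to1$.

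Let $\omega=\sum_i\mathbf e_i\otimes\mathbf e_i$, where $(\mathbf e_i)$ is the standard basis. For $y\in\mathrm{Sym}^{k-2}$, the tensor $C^*y$ is the symmetrization of $\omega\otimes y$. Expand $\|C^*y\|^2$ as an average over permutations. Those preserving $\{1,2\}$ form a fraction $1/\binom k2$, and each contributes $n\|y\|^2$. Every other permutation contributes $\|y\|^2$ or the squared norm of a contraction of $y$. Thus the nonzero eigenvalues of $J$ are at least $n/\binom k2$.

Expand $M_0$ by Wick's formula, grouping matchings by the number of pairs among the row indices. Each group is positive semidefinite on $\mathrm{Sym}^k$. The first two groups are $I$ and $\frac12\binom k2J$, which gives $M_0\succeq I+J/2$.

Finally, $\operatorname{tr}M_0=\mathbb E\|\zeta\|^{2k}/k!\sim N$ and $\|M_0\|_F^2=O(n^k)$. Hence $\tau(WM_0)$ is centered with variance $O(N^{-2})$. ∎

## Appendix B: Proofs Related to the State Evolution

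### A. A Useful Lemma

Call an orientation *balanced* if every vertex has $k$ incoming and $k$ outgoing edges, counting legs.

**Lemma 7.** *Every letter has a balanced orientation, with its left legs entering and its right legs leaving, that is strongly connected on its vertices.*

*Proof:* We prove an auxiliary statement by induction. For any choice of $k$ legs as inputs and the others as outputs, there is a balanced orientation in which every vertex is reachable from every input and can reach every output.

This is clear for one vertex. Consider a chain of at least two letters, and suppose that $j$ inputs lie at its left end. At each junction, orient $j$ edges rightward and $k-j$ leftward. Every constituent letter then has $k$ inputs, so the induction hypothesis applies to it.

If $j\in\{0,k\}$, the auxiliary statement follows by moving along the chain. If $0<j<k$, every junction can be crossed in both directions. From any vertex we can enter a neighboring letter, and from the entry point we can reach all of its vertices. The orientation is thus strongly connected, which again gives the auxiliary statement.

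By Definition 1, the designated left legs of a nontrivial letter fall under the case $0<j<k$. ∎

Attach the left legs of a letter to a source and its right legs to a sink. In a balanced orientation, every source–sink cut has $k$ more forward edges than backward edges. Lemma 7 therefore gives the following property.

> **(P)** Every source–sink cut of a letter has at least $k$ edges, counting legs. Equality holds only when all its vertices lie on one side.

### B. Proof of Lemma 3

The covariance of $W$ is

$$
\mathbb EW_{\mathbf i}W_{\mathbf j}=\frac1{k!\,n^k}\sum_{\sigma\in S_{2k}}\mathbf 1\{\mathbf i=\sigma\mathbf j\}.
$$

Consider the trace of a product of letters $\ell_1,\dots,\ell_p$. Let $\ell_i$ have $\nu_i$ vertices, and put $\nu=\sum_i\nu_i$.

Wick's formula sums over *contractions*. A contraction pairs the vertices and specifies a bijection between the slots of each pair. No pair lies within a letter, or within a Wick block. A contraction with $f$ closed index loops contributes $(k!)^{-\nu/2}n^{f-k\nu/2}$. The number of contractions does not depend on $n$.

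*Step 1: An upper bound for each contraction.* Fix a contraction. Call a vertex *early* if its partner lies in an earlier letter, and *late* otherwise.

Process the letters from left to right. After $i$ letters, the open ends are the left legs of $\ell_1$, the right legs of $\ell_i$, and the slots of vertices whose partners have not yet appeared. Let $\Psi_i$ be the partial contraction, with a factor $n^{-k/2}$ for each processed vertex. It is a scalar times a product of Kronecker deltas joining the open ends. Initially, $\Psi_0$ is the identity on $k$ wires, so $\|\Psi_0\|^2=n^k$.

In $\ell_i$, put the early vertices on the source side and the late vertices on the sink side. Let $w_i$ be the size of this cut. Then $\Psi_i=A_i\Psi_{i-1}$, where $A_i$ is $n^{-k\nu_i/2}$ times a tensor product. It acts as the identity on untouched ends and has one factor for each edge or leg of $\ell_i$:

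- the identity, if the edge crosses the cut;
- the functional $\langle\omega,\cdot\rangle$, if both ends are on the source side;
- the vector $\omega$, if both ends are on the sink side.

There are $k\nu_i+k$ edges and legs, and $\|\omega\|=\sqrt n$. By (P),

$$
\|A_i\|=n^{(k-w_i)/2}\le1.
$$

Thus $n^{f-k\nu/2}=\langle\Psi_0,\Psi_p\rangle\le n^k$. Call the contraction *dominant* if equality holds. All other contractions contribute $O(n^{k-1})$.

*Step 2: Dominant contractions.* Dominance forces $w_i=k$ and $\|\Psi_i\|=\|\Psi_{i-1}\|$ for every $i$. By (P), each letter is entirely early or entirely late. Let $\ell_j$ be the first early letter.

No slots have been identified before $\ell_j$. The deltas in $\Psi_{j-1}$ are therefore exactly the edges and legs of the chain $\ell_1\cdots\ell_{j-1}$.

The map $A_j$ applies $n^{-1/2}\langle\omega,\cdot\rangle$ along every internal edge and every left leg of $\ell_j$. This preserves the norm only if each such pair of ends is already joined by a delta. Let $\mathcal V$ be the set of partners of the vertices of $\ell_j$. We conclude that the internal edges of $\ell_j$ correspond to edges within $\mathcal V$, and that its left legs correspond to the right legs of the chain.

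Only $k$ slots of $\mathcal V$ remain. Putting $\mathcal V$ on the sink side thus gives a cut of the chain with at most $k$ edges. Orient each letter by Lemma 7, and orient the junctions rightward. This cut has no backward edge. By strong connectivity, $\mathcal V$ is the vertex set of a terminal segment $\ell_i\cdots\ell_{j-1}$, and the remaining slots are the left legs of that segment.

So $\ell_j$ is isomorphic to the segment, with left and right exchanged. If $i<j-1$, a junction gives a cut of $\ell_j$ that has $k$ edges and vertices on both sides. This contradicts (P). Hence $i=j-1$.

We call this configuration a *mirror pair*. It closes $k\nu_j$ loops, which cancels its power of $n$, and it leaves a permutation of the $k$ wires. Delete the pair and absorb the permutation into a neighboring letter. The remaining contraction is dominant. By induction, every dominant contraction reduces to a wire permutation by successive deletion of mirror pairs. In particular, it induces a noncrossing pairing $\pi$ of the letters.

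*Step 3: Summation.* Sum over all contractions that reduce in this way and induce a given $\pi$. Including the nondominant ones changes the total by only $O(n^{k-1})$.

For an adjacent pair of $\pi$, sum over all its mirror pairs and all its constituent letters. The result is a combination of wire permutations with coefficients independent of $n$. By $\Gamma$-invariance, it is a scalar multiple of the projection onto $\mathrm{Sym}^k$. The case $p=2$ shows that $c$ exists and equals this scalar.

Repeating the deletion gives $N\prod_{\{i,j\}\in\pi}c(Y^{(i)},Y^{(j)})$. The Wick blocks exclude exactly those $\pi$ with a pair inside a block. ∎

### C. Proof of Lemma 4

The formula in Lemma 3 is also the moment formula for Wick products in a free semicircular family. In such a family, the $r$th Wick power of a unit-variance element is its $U_r$ polynomial [22]. Expanding the squared norm therefore gives

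$$
\|Y^{\diamond r}-U_r(Y)\|_2\to0\qquad\text{for }Y\in\mathcal Y,\ c(Y,Y)=1.
$$

Approximate $X$ by such a $Y$, and put $T=\sum_{r=2}^{r_0}d_rY^{\diamond r}$. By the Lipschitz property of $D$ and convergence of all moments of $Y$,

$$
\limsup_n\|D(X)-T\|_2\le\operatorname{Lip}(D)\limsup_n\|X-Y\|_2+\Big(\sum_{r>r_0}d_r^2\Big)^{1/2}.
$$

The right side can be made arbitrarily small. Define $Y'$ and $T'$ in the same way for $X'$.

We have $\mathbb ET=0$, and $RT\in\mathcal Y$ by (9). A block of length at least two cannot be paired with a single letter. Hence $c(T,Z)=0$ for all $Z\in\mathcal Y$. Two blocks have only one permitted noncrossing pairing, and only when their lengths agree. Hence

$$
c(T,T')=\sum_{r=2}^{r_0}d_r^2\,c(Y,Y')^r.
$$

By (6) and $RW=(m-1)W$,

$$
\begin{aligned}
c(RT,RT')&=(m-1)c(T,T')+(m-2)c(T,RT')=(m-1)c(T,T'),\\
c(RT,W)&=(m-1)c(T,W)=0.
\end{aligned}
$$

The map $R$ has norm $m-1$, so all these statements pass to the limit of the approximation. ∎

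## Appendix C: Proof of Lemma 6

Put $\delta=\epsilon/4$ and $X_Q=QXQ$. Choose a $C^1$, $1$-Lipschitz function $\varphi$ that vanishes on $[-\theta-\delta,\infty)$ and satisfies

$$
(x+\theta+2\delta)_-\le\varphi(x)\le(x+\theta)_-.
$$

Let $\chi(x)=\min\{1,(x+\theta)_-/\delta\}$, and set

$$
h=\varphi(X_Q),\qquad K=h-\mathbb Eh.
$$

Then $K$ is regular.

Compression by $Q$ does not increase the distance to the set $\{Z\succeq-\theta I\}$. Thus $\|h\|_2\to0$, $\|K\|_2\to0$ and $\|\chi(X_Q)\|_2\to0$.

The means $\mathbb Eh$ and $\mathbb E\chi(X_Q)$ are $O(n)$-invariant and supported on the range of $Q$. By Schur's lemma, each is a multiple of $Q$. Since $\tau(Q)\to1$, both have operator norm $o(1)$.

*Step 1: The negative eigenspace avoids product vectors.* Let $\Xi$ be the spectral projection of $X_Q$ onto $(-\infty,-\theta-\delta]$, so that $\Xi\preceq\chi(X_Q)$. Define

$$
\Lambda=\max_{1\le j<k}\ \sup_{y,y'}\langle y\otimes y',\Xi(y\otimes y')\rangle,
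$$

where $y\in(\mathbb R^n)^{\otimes j}$ and $y'\in(\mathbb R^n)^{\otimes(k-j)}$ are unit vectors. These vectors have dimension at most $n^{k-1}$. Applying (12) to $\chi(X_Q)-\mathbb E\chi(X_Q)$ gives

$$
\mathbb E\Lambda\le o(1)+O(n^{-1/2})\to0. \tag{14}
$$

*Step 2: The permuted correction has small norm.* Fix $\sigma\notin\Gamma$. Let $W'$ be an independent copy of $W$, and let $\mathrm dh(W)$ be the derivative of $h$ with respect to $W$. It exists almost everywhere.

Integrate along $W\cos\vartheta+W'\sin\vartheta$ for $0\le\vartheta\le\pi/2$. This gives the Maurey–Pisier bound [21]

$$
\mathbb E\|K^\sigma\|\le\frac\pi2\,\mathbb E\big\|(\mathrm dh(W)[W'])^\sigma\big\|. \tag{15}
$$

For unit vectors $y,y'\in\mathbb R^{n^k}$, write $\langle y,Z^\sigma y'\rangle=\langle B,Z\rangle$. Since $\sigma\notin\Gamma$, the row indices of $B$ come partly from $y$ and partly from $y'$. So do its column indices. Up to permutations within the rows and within the columns,

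$$
B=B_1\otimes B_2,
$$

where $B_1$ and $B_2$ are reshapings of $y$ and $y'$ with unit Frobenius norm.

Both $BB^T$ and $B^TB$ are therefore convex combinations of projections onto product vectors. As $\Xi$ is invariant under these index permutations,

$$
\|\Xi B\|_F^2\le\Lambda,\qquad \|B\Xi\|_F^2\le\Lambda.
$$

In an eigenbasis of $X_Q$, the derivative of $\varphi$ multiplies the $(i,j)$ entry by the divided difference of $\varphi$ at the $i$th and $j$th eigenvalues. This factor is at most one in absolute value. It vanishes unless one of the two eigenvectors lies in the range of $\Xi$.

The map from $W$ to $X$ is uniformly Lipschitz. It follows that, conditionally on $W$, the variable $\langle B,\mathrm dh(W)[W']\rangle$ is centered Gaussian with variance $O(\Lambda/n^k)$, uniformly in $y,y'$.

The operator norm in (15) is at most twice the maximum over two $1/4$-nets. There are at most $9^{2n^k}$ pairs of net points. Therefore, by (14),

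$$
\mathbb E\|K^\sigma\|=O(\mathbb E\sqrt\Lambda)\to0.
$$

Summing over $\sigma$ gives $\mathbb E\|RK\|\to0$.

*Step 3: Conclusion.* By the choice of $\varphi$,

$$
X_Q+h\succeq-(\theta+2\delta)I.
$$

Moreover, $X-X_Q=(I-Q)X+QX(I-Q)$. The Cauchy–Schwarz inequality and Lemma 2 give

$$
X-X_Q\succeq-\delta I-\frac{\|X\|^2}{\delta}(I-Q)\succeq-\delta I-\binom k2\frac{\|X\|^2}{\delta n}J.
$$

By (12), $\mathbb E\|X\|=O(1)$, so the coefficient of $J$ tends to zero in probability. Finally,

$$
X+K+\gamma RK=(X_Q+h)+(X-X_Q)-\mathbb Eh+\gamma RK.
$$

The last two terms vanish in operator norm, in probability. Combining the bounds proves the lemma. ∎
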